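\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\diff}{\mathrm d}
\newcommand{\del}{\partial}
\newcommand{\br}{\mathbf r}
\newcommand{\bu}{\mathbf u}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Complete toric anti-self-dual Einstein metrics]{Complete toric anti-self-dual Einstein metrics via holomorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete anti-self-dual Einstein four-manifolds of negative scalar curvature with an isometric two-torus action. Nothing is assumed about their topology or their behaviour at infinity. Each is determined by one holomorphic function with positive imaginary part and some elementary auxiliary data, and every such function occurs. This is a global counterpart of the local classifications of Fine and Calderbank--Pedersen. It removes the asymptotic hypotheses from a recent theorem of Araneda--Lucietti--Rallabhandi, at the cost of a much longer list of metrics.
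\end{abstract}

\maketitle

\section{Introduction}

An anti-self-dual Einstein metric of non-zero scalar curvature with two commuting Killing fields is governed, locally, by linear equations. Calderbank--Pedersen \cite{CP} express it in terms of an eigenfunction of the hyperbolic Laplacian. Fine \cite{Fine}, building on \cite{DF}, shows that the germs of such metrics at generic points correspond to germs of odd holomorphic functions. Neither result says which germs belong to complete metrics. In positive scalar curvature the only complete examples are the four-sphere and the complex projective plane \cite[13.30]{Besse}. This article answers the question in negative scalar curvature.

The local theory is recalled in \S\ref{review}. The metric is described by two functions on the space of orbits $Q$, which is a Riemann surface, possibly with boundary:
\begin{itemize}
\item a holomorphic function $\zeta=\eta+i\rho$, with $\rho>0$ in the interior of $Q$;
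\item a positive solution $f$ of the linear equation $\operatorname{div}(\rho^{-1}\nabla f)=0$.
\end{itemize}
They must satisfy the non-linear condition $\Delta\log f<0$. The main result (Theorem \ref{main}) is that the complete metrics are exactly those in the following three families.
\begin{itemize}
\item $Q$ is the strip $0\le\im z<\pi/2$, and $\zeta$ is real on the real axis. There $f$ is a concave piecewise affine function of $\eta$ whose pieces record the isotropy groups, and $f$ is the least positive solution with these boundary values.
\item $Q$ is the disc, and $f/\sqrt\rho$ is a multiple of a Martin kernel.
\item $Q$ is the punctured disc, and $f/\sqrt\rho$ is a multiple of the Green function.
\end{itemize}
There is no further condition on $\zeta$. It need not be injective, it may have critical points, and it need have no regularity at infinity. The inequality $\Delta\log f<0$ and completeness both hold automatically. It follows that a complete metric with torus symmetry is, like a germ, essentially one holomorphic function (Theorem \ref{classification}). The result also lists the manifolds which carry these metrics and covers, up to covering spaces, any pair of commuting Killing fields (\S\ref{consequences}).

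The closest earlier work is that of Calderbank--Singer \cite{CS1}. They construct complete examples, including infinite-dimensional families, on resolutions of cyclic quotient singularities with $c_1<0$. They also prove that a sphere of special orbits has self-intersection at least $3$ in absolute value. Examples of infinite topological type are given in \cite{CS3}, and further examples in \cite{BCGP,CP}. In the opposite direction, Araneda--Lucietti--Rallabhandi \cite{ALR} prove that a complete toric metric is one of the multipole solutions of \cite{CP,CS1}, provided that one of its conformal K\"ahler metrics is globally defined and extends to an ALE space with no further fixed points. That is the strongest classification in the complete negative case of which we are aware. With less symmetry there are existence theorems for conformally compact metrics, due to Biquard \cite{Biquard}, Li--Liu \cite{LL1} and Chang--Liu \cite{ChangLiu}, and for metrics with a cusp, due to Li--Liu \cite{LL2}. The analogous classification of complete hyperk\"ahler metrics with triholomorphic symmetry is due to Bielawski \cite{Bielawski}.

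Our proof does not use twistor spaces. Its main step, used in both directions, is a lower bound for the metric on $Q$ by a Poincar\'e metric, in the manner of the Schwarz lemmas of Ahlfors and Yau \cite{Ahlfors,Yau2}. The inequality $\Delta\log f<0$ comes from the nodal line argument in the Rad\'o--Kneser theorem on harmonic maps \cite{Duren}.

\section{Review of the local geometry}\label{review}

Manifolds are connected and oriented, and Einstein metrics are scaled to have scalar curvature $-12$. A basis of the lattice of $T^2=\R^2/2\pi\Z^2$ gives Killing fields $X_1,X_2$, and we write $(s,t)$ for $sX_1+tX_2$. Unadorned symbols $\nabla$, $\Delta$, $|\cdot|$ on a Riemann surface refer to the flat metric of a holomorphic coordinate $z=x+iy$. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{The toric ansatz}

An oriented orthonormal coframe, written as $\theta=e^1+ie^2$, $\tau=e^3+ie^4$, gives a frame of $\Lambda^+$ by
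\[
\omega_1+i\omega_2=\theta\wedge\tau,\qquad \omega_3=\tfrac i2(\theta\wedge\bar\theta+\tau\wedge\bar\tau).
\]
We declare such frames to be oriented and orthonormal, and write the Levi-Civita connection on $\Lambda^+$ as $\diff+\cA\times$. The metric is anti-self-dual and Einstein with scalar curvature $-12$ if and only if
\begin{equation}\label{structure}
\diff\cA_i+\cA_j\wedge\cA_k=\omega_i\qquad(i,j,k\text{ cyclic}).
\end{equation}
Moreover, any $\cA$ solving \eqref{structure} is torsion-free by the Bianchi identity, and so is the Levi-Civita connection. These facts are well known; see \cite{Besse,Fine2}.

A Killing field $X$ has a moment map $\mu_X\in\Gamma(\Lambda^+)$, defined by $\nabla_X-\mathcal L_X=\mu_X\times$. In an $X$-invariant frame, $\mu_X=\cA(X)$. Put $\mu_i=\mu_{X_i}$ and $A=|X_1\wedge X_2|$.

The next result is the theorem of Calderbank--Pedersen \cite{CP}, except that $\zeta$ is allowed to have critical points or to be constant. We need these cases, so we include a proof.

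\begin{proposition}\label{local}
Let $g$ be anti-self-dual and Einstein, with pointwise independent commuting Killing fields $X_1,X_2$. On the local space of orbits there are a holomorphic function $\zeta=\eta+i\rho$, with $\rho>0$, and a function $f>0$, determined by
\begin{equation}\label{moment}
|\mu_{(s,t)}|=|s+t\zeta|/f.
\end{equation}
They satisfy $A=\rho/f^2$. With $\br=\nabla\log\rho$ and $\bu=\nabla\log f$, they also satisfy
\begin{gather}
Lf:=\Delta f-\br\cdot\nabla f=0,\label{eq}\\
\lambda:=|\bu|^2-\bu\cdot\br=-\Delta\log f>0.\label{lambda}
\end{gather}
The orthogonal distribution to the orbits is integrable, and in coordinates with $X_i=\del/\del\phi_i$,
\begin{equation}\label{metric}
g=\lambda|\diff z|^2+\lambda^{-1}|\Xi|^2,\qquad
f\,\Xi=\zeta'\diff\phi_2-2(\log f)_z(\diff\phi_1+\zeta\,\diff\phi_2).
\end{equation}
Conversely, given such $\zeta$ and $f$, the metric \eqref{metric}, oriented by $\diff x\wedge\diff y\wedge\diff\phi_1\wedge\diff\phi_2$, is anti-self-dual and Einstein and satisfies \eqref{moment}.
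\end{proposition}

\begin{proof}
Work in an invariant frame. Evaluating \eqref{structure} on $X_1,X_2$ gives $\omega(X_1,X_2)=\mu_1\times\mu_2$, so $|\mu_1\times\mu_2|=A>0$. We can therefore choose the frame so that $f\mu_1=(1,0,0)$ and $f\mu_2=(\eta,\rho,0)$ with $f,\rho>0$. Then \eqref{moment} holds, $A=\rho/f^2$, and $\cA_3$ is basic. The orbits are complex curves for $\omega_3$, so we may take $\tau$ to be vertical and $\theta=\sqrt\lambda\,\diff z$, where $\lambda|\diff z|^2$ for now denotes the quotient metric. Put $\beta=\cA_1+i\cA_2$. Then \eqref{structure} reads
\begin{equation}\label{structure2}
\diff\beta+i\cA_3\wedge\beta=\theta\wedge\tau,\qquad
\diff\cA_3+\tfrac i2\beta\wedge\bar\beta=\omega_3.
\end{equation}

The mixed part of the second equation shows that $\beta$ vanishes on horizontal vectors. So $\beta=(\vartheta_1+\zeta\vartheta_2)/f$, where the $\vartheta_i$ are the connection forms of the horizontal distribution. The horizontal part of the first equation is $\diff\vartheta_1+\zeta\diff\vartheta_2=0$, whence $\vartheta_i=\diff\phi_i$ locally. Its mixed part says that $\diff(1/f)+i\cA_3/f$ and $\diff(\zeta/f)+i\zeta\cA_3/f$ are of type $(1,0)$. Thus $\zeta$ is holomorphic, $\cA_3=-*\diff\log f$ and $\tau=\Xi/\sqrt\lambda$. Finally,
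\[
\tfrac i2\Xi\wedge\bar\Xi=(|\bu|^2-\bu\cdot\br)A\,\diff\phi_1\wedge\diff\phi_2 ,
\]
so the horizontal and vertical parts of the second equation are $\lambda=-\Delta\log f$ and $\lambda=|\bu|^2-\bu\cdot\br$. The equality of these two expressions is \eqref{eq}.

Conversely, given $\zeta$ and $f$, the same formulae for $\beta,\cA_3,\theta,\tau$ solve \eqref{structure2}.
\end{proof}

By \eqref{moment}, passing to another oriented basis $(s,t),(s',t')$ replaces $\zeta$ by $(s'+t'\zeta)/(s+t\zeta)$ and $f$ by $f/|s+t\zeta|$. The functions $|s+t\zeta|$ themselves solve \eqref{eq}. In terms of $F=f/\sqrt\rho=A^{-1/2}$, equations \eqref{eq} and \eqref{lambda} become
\begin{equation}\label{Feq}
\Delta F=\tfrac34|\br|^2F,\qquad \lambda=|\nabla\log F|^2-\tfrac14|\br|^2.
\end{equation}
Write $g_Q=\lambda|\diff z|^2$. On invariant functions, the Laplacian of the four-manifold is
\begin{equation}\label{laplacian}
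\Delta_M=\lambda^{-1}\bigl(\Delta+(\br-2\bu)\cdot\nabla\bigr).
\end{equation}
Using $\Delta\log\rho=-|\br|^2$, it follows that, for any non-zero $X=(s,t)$,
\begin{equation}\label{identities}
|\nabla\log A|_Q^2=4+\frac{|\br|^2}{\lambda},\qquad \Delta_M\log A=6,\qquad \Delta_M\frac1{|\mu_X|}=-\frac2{|\mu_X|}.
\end{equation}
The last equation reflects Tod's observation \cite{Tod} that $|\mu_X|^{-2}g$ is scalar-flat K\"ahler.

\subsection{Behaviour along the axis}

Here $\zeta$ is used as the coordinate, on a half-disc in $\{\rho\geq0\}$ centred at a real point $\eta_0$. The role of piecewise affine boundary values goes back to Joyce \cite{Joyce} and Calderbank--Singer \cite{CS1,CS2}.

\begin{lemma}\label{expansion}
Let $f$ solve \eqref{eq} for $\rho>0$ and be continuous up to $\rho=0$, with boundary values $p+q\eta-k|\eta-\eta_0|$. Then
\[
f=p+q\eta-k|\zeta-\eta_0|+\rho^2h,
\]
where $h$ is harmonic on a ball in $\R\times\R^4$, with $\rho$ the radius in $\R^4$. In particular $h$ is a smooth function of $(\eta,\rho^2)$. If $f(\eta_0)>0$, then $\lambda=k/(f|\zeta-\eta_0|)+O(1)$ near $\eta_0$, and if also $k=0$ then $\lambda$ is smooth in $(\eta,\rho^2)$.
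\end{lemma}

\begin{proof}
The functions $1$, $\eta$ and $|\zeta-\eta_0|$ solve \eqref{eq}, and $L(\rho^2h)=\rho^2(h_{\eta\eta}+h_{\rho\rho}+3h_\rho/\rho)$. So $h$ is harmonic off the axis, and $h=o(\rho^{-2})$. The axis has codimension four, so the singularity is removable. The rest follows from $\lambda=|\bu|^2-f_\rho/(\rho f)$.
\end{proof}

Call a function $f_0$ on an open interval \emph{unimodular} if:
\begin{itemize}
\item it is positive, concave and piecewise affine, with a discrete set of corners;
\item its pieces are $p_j+q_j\eta$, where each $v_j=(p_j,q_j)$ is a primitive vector in $\Z^2$, and consecutive vectors $v_j,v_{j+1}$ form a basis of $\Z^2$.
\end{itemize}
The open intervals on which $f_0$ is affine are its \emph{edges}. Concavity and positivity give $\det(v_j,v_{j+1})=-1$ when the edges are numbered from left to right.

\begin{lemma}\label{smooth}
Suppose that $f$ has unimodular boundary values, and that $\lambda>0$ in the interior and on the edges. Then \eqref{metric} extends to a smooth metric when the circle generated by $v_j$ is collapsed over the $j$th edge and the whole torus is collapsed over each corner.
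\end{lemma}

\begin{proof}
Near an edge, change basis so that $v_j=X_1$. Then $f=1+\rho^2h$, and $\lambda=-2h$ on the axis. Writing $E$ for any smooth function of $(\eta,\rho^2)$,
\begin{align*}
\re\Xi&=\diff\phi_2+\rho^2(E\,\diff\phi_1+E\,\diff\phi_2),\\
\im\Xi&=-\rho\lambda\,\diff\phi_1+\rho(E\rho^2\diff\phi_1+E\,\diff\phi_2).
\end{align*}
So $g$ is the sum of $\lambda(\diff\eta^2+\diff\rho^2+\rho^2\diff\phi_1^2)+\lambda^{-1}\diff\phi_2^2$ and a quadratic expression in the smooth forms $\rho^2\diff\phi_1$, $\diff\phi_2$, which has smooth coefficients and vanishes on the axis.

Near a corner, arrange that $v_j=X_1$ and $v_{j+1}=X_1-X_2$, so that $f_0=\min(1,1-\eta)$. Use the coordinate $z=r_1+ir_2$ with $z^2=\zeta$, and angles $\theta_1,\theta_2$ dual to $v_j,v_{j+1}$. Then $f=1-r_1^2+\rho^2h$. Both $f$ and $\lambda$ are smooth in $(r_1^2,r_2^2)$, and $\lambda(0)=2$. Moreover
\[
\re\Xi=r_1(a_{11}\diff\theta_1+a_{12}\diff\theta_2),\qquad \im\Xi=r_2(a_{21}\diff\theta_1+a_{22}\diff\theta_2),
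\]
with $a_{il}$ smooth in $(r_1^2,r_2^2)$. Smoothness along the two edges implies that $a_{21}$ and $a_{11}^2-\lambda^2$ are divisible by $r_1^2$, and that $a_{12}$ and $a_{22}^2-\lambda^2$ are divisible by $r_2^2$. So $g$ is the sum of $\lambda\sum(\diff r_i^2+r_i^2\diff\theta_i^2)$ and a quadratic expression, with smooth coefficients, in the smooth forms $r_i^2\diff\theta_i$.
\end{proof}

\subsection{Results from analysis}\label{analysis}

Let $M$ be complete with Ricci curvature bounded below. The Cheng--Yau estimate \cite{ChengYau} says that $|\nabla\log f|$ is bounded for any positive solution of $\Delta_Mf=-2f$. The Omori--Yau principle \cite{Yau1} says that, for any smooth $\varphi$ which is bounded below, there is a sequence of points along which $\varphi\to\inf\varphi$, $|\nabla\varphi|\to0$ and $\liminf\Delta_M\varphi\geq0$. We use it in the following form.

\begin{lemma}\label{OY}
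Let $\psi\colon M\to(-\infty,\infty]$ be continuous. Suppose that, where it is finite, it is smooth and
\[
\Delta_M\psi\le c_1-c_2e^{-\psi}+C(1+e^{-\psi/2})|\nabla\psi|
\]
with $c_1,c_2>0$. Then $e^\psi\geq c_2/c_1$.
\end{lemma}

\begin{proof}
The function $\varphi=e^{\psi/2}$ satisfies
\[
2\varphi\Delta_M\varphi\le c_1\varphi^2-c_2+2C(1+\varphi)|\nabla\varphi|+2|\nabla\varphi|^2.
\]
Smoothly truncate its large values and apply the Omori--Yau principle.
\end{proof}

Next let $\zeta$ be a holomorphic map from the unit disc $\D$ to the upper half-plane. The Schwarz--Pick lemma gives $|\br|^2\le4/(1-|z|^2)^2$. So the equation for $F$ in \eqref{Feq} has the form $\Delta_{\rm hyp}F=VF$ with $0\le V\le3/4$. Its Green function $G$ is at most that of the Laplacian, so $G(\cdot,p)$ tends to zero at $\del\D$. Since $-\Delta_{\rm hyp}+V\geq1/4$, Ancona's theorem \cite{Ancona} applies and gives the following.
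\begin{itemize}
\item For each $\xi\in\del\D$ the \emph{Martin kernel} $K_\xi=\lim_{p\to\xi}G(\cdot,p)/G(0,p)$ exists.
\item Every positive solution is the integral of $K_\xi$ against a positive measure on $\del\D$.
\item $K_\xi(z)\le CG(z,0)$ when $z$ and $\xi$ range over disjoint closed subsets of $\overline\D$.
\end{itemize}

\begin{lemma}\label{martin}
A positive solution $F$ which tends to zero at every point of $\del\D\setminus\{\xi\}$ is a multiple of $K_\xi$.
\end{lemma}

\begin{proof}
Restrict the measure of $F$ to a closed arc not containing $\xi$. The resulting solution is at most $F$, and it tends to zero at $\xi$ by the third property. So it tends to zero on all of $\del\D$, and vanishes by the maximum principle.
\end{proof}

\section{Complete toric anti-self-dual Einstein metrics}

Let $S$ be the strip $|y|<\pi/2$. The data which appear in the classification are of three types.
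\begin{enumerate}
\item[(I)] A holomorphic function $\zeta$ on $S$, real on $\R$ and with $\rho>0$ for $y>0$, and a unimodular function $f_0$ on the interval $\zeta(\R)$. Here $Q=S\cap\{y\geq0\}$, and $f$ is the least non-negative solution of \eqref{eq} which is continuous on $Q$ and equals $f_0\circ\zeta$ on $\R$. The four-manifold is $Q\times T^2$, collapsed as in Lemma \ref{smooth}.
\item[(II)] A holomorphic function $\zeta$ on $\D$ with $\rho>0$, a point $\xi\in\del\D$ and a constant $c>0$. Here $Q=\D$ and $F=cK_\xi$. The four-manifold is $Q\times T^2$.
\item[(III)] A holomorphic function $\zeta$ on $\D$ with $\rho>0$, a constant $c>0$ and an element of $T^2$. Here $Q=\D\setminus\{0\}$ and $F=cG(\cdot,0)$. The four-manifold is the flat $T^2$-bundle over $Q$ with the given element as holonomy.
\end{enumerate}
In each case the metric is \eqref{metric}. In type (I), $\zeta'>0$ on $\R$ by the Hopf lemma, so $\zeta$ is a coordinate near each point of the axis. The existence of the least solution is part of Proposition \ref{sufficient}.

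\subsection{Differential inequalities for the quotient metric}

\begin{lemma}\label{curvature}
Let $\zeta,f$ satisfy \eqref{eq} and \eqref{lambda}, and put $\kappa=|\br|^2/(4\lambda+|\br|^2)$. Then
\begin{equation}\label{ineq1}
\Delta\log\lambda\le2\lambda+\tfrac14|\br|^2.
\end{equation}
Where $\zeta'\neq0$, the function $w=\log(\lambda/|\zeta'|^2)$ satisfies
\begin{equation}\label{ineq2}
\Delta w+\kappa\,\br\cdot\nabla w\le6\lambda.
\end{equation}
\end{lemma}

\begin{proof}
Put $a=(\log A)_z$ and $b=-(\log\rho)_z$. Then
\[
\lambda=|a|^2-|b|^2,\qquad a_{\bar z}=\tfrac12\lambda-|b|^2,\qquad b_{\bar z}=|b|^2=\tfrac14|\br|^2,\qquad \kappa=|b|^2/|a|^2.
\]
Define $\hat a=a_z+\frac12a^2$ and $\hat b=b_z+b^2+\frac32ab$. Differentiation gives
\[
\lambda_z=\bar a\hat a-\bar b\hat b,\quad
\hat a_{\bar z}=\tfrac12\lambda_z-\bar b\hat b+\tfrac12a|a|^2,\quad
\hat b_{\bar z}=\bar b\hat b+b\bigl(\tfrac34\lambda+\tfrac12|b|^2\bigr),
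\]
and hence $\lambda_{z\bar z}=|\hat a|^2-|\hat b|^2+\lambda(\frac12\lambda+\frac14|b|^2)$. Since $\lambda(|\hat a|^2-|\hat b|^2)-|\lambda_z|^2=-|a\hat b-b\hat a|^2$, we obtain
\[
\Delta\log\lambda=2\lambda+|b|^2-4\lambda^{-2}|a\hat b-b\hat a|^2.
\]
This proves \eqref{ineq1}.

Where $\zeta'\neq0$ we have $b_z=b^2+b\zeta''/\zeta'$, so
\[
\bar a(a\hat b-b\hat a)=\lambda\hat b-b\lambda_z=-\lambda b\,\bigl(\tfrac12\log\rho+3\log f+w\bigr)_z .
\]
Therefore $\Delta w=2\lambda+\frac14|\br|^2-\kappa|\frac12\br+3\bu+\nabla w|^2$. Expand the square, using $\frac14(1-\kappa)|\br|^2=\kappa\lambda$ and $\br\cdot\bu=|\bu|^2-\lambda$, to get
\[
\Delta w+\kappa\,\br\cdot\nabla w=(2+4\kappa)\lambda-3\kappa|\bu|^2-\kappa|3\bu+\nabla w|^2\le6\lambda.\qedhere
\]
\end{proof}

On the disc, put $\lambda_\D=4/(1-|z|^2)^2$. Then $\Delta\log\lambda_\D=2\lambda_\D$ and $|\br|^2\le\lambda_\D$, so \eqref{ineq1} gives
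\begin{equation}\label{disc}
\Delta\psi\le2\lambda-\tfrac74\lambda_\D,\qquad \psi=\log(\lambda/\lambda_\D).
\end{equation}
On the strip, $|\br|$ blows up along the axis, and we need \eqref{ineq2} as well. The Poincar\'e metric of $S$ is $g_S=|\diff z|^2/\cos^2y$.

\begin{lemma}\label{strip}
Let $\zeta$ be as in {\rm(I)}.
\begin{enumerate}
\item $\rho=\sigma\sin2y$, where $\sigma$ is smooth and positive on $S$ and $|\nabla\log\sigma|\le2/\cos y$. Also $|\br|\le2/\sin2y$ for $y>0$.
\item There are universal constants $N,c_0>0$ with the following property. Put $\lambda_S=e^{Ny^2}/\cos^2y$. Let $\chi=\kappa$ for $y\le1/8$ and $\chi=0$ for $y>1/8$. If $f$ satisfies \eqref{eq} and \eqref{lambda} on an open subset of $\{y>0\}$, then
\begin{equation}\label{stripineq}
\Delta\psi+\chi\,\br\cdot\nabla\psi\le6\lambda-c_0\lambda_S,\qquad\psi=\log(\lambda/\lambda_S).
\end{equation}
\end{enumerate}
\end{lemma}

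\begin{proof}
Apply the Herglotz representation to $\rho$ in the variable $e^{2z}$. It shows that $\rho/\sin2y$ is a positive superposition of $e^{\pm2x}$ and the functions $|\cosh(z-t)|^{-2}$, $t\in\R$. Since $|\tanh z|\le1/\cos y$, this gives the bound on $\sigma$. The bound on $\br$ is the Schwarz--Pick lemma on $0<y<\pi/2$.

For $|y|\le1/4$ it follows that $\re\zeta'=\rho_y\geq\sigma(2\cos2y-4|\sin y|)>0$. So $\arg\zeta'$ is a bounded harmonic function there, and the first two derivatives of $\log\zeta'$ are universally bounded for $|y|\le1/8$. As $\log|\zeta'|$ is even in $y$, and $\br=2\cot2y\,\nabla y+\nabla\log\sigma$, we find that $\br\cdot\nabla\log|\zeta'|$ is universally bounded for $0<y\le1/8$. In this region $\br\cdot\nabla\log\lambda_S\geq0$ too.

Now $\Delta\log\lambda_S=2N+2/\cos^2y$. For $y\le1/8$, inequality \eqref{ineq2} bounds the left side of \eqref{stripineq} by $6\lambda-2N-2/\cos^2y+C$. For $y>1/8$, inequality \eqref{ineq1} bounds it by $2\lambda+1/\sin^22y-2N-2/\cos^2y$. When $N$ is large, both are at most $6\lambda-1/\cos^2y$. Take $c_0=e^{-N\pi^2/4}$.
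\end{proof}

\subsection{The space of orbits}

In this subsection and the next, $(M,g)$ is a complete anti-self-dual Einstein manifold of scalar curvature $-12$ with an effective isometric $T^2$-action. The quotient $Q=M/T^2$ is a complete metric space. Let $Q^\circ=\{A>0\}$. It is connected, because the zero set of $A$ has codimension at least two in $M$.

By \eqref{identities}, $A$ has no critical points where it is positive. The stabiliser of such a point fixes the orbit directions, $\nabla A$ and the orientation, and so is trivial. Thus $Q^\circ$ is a Riemann surface on which $\zeta$ and $f$ are globally defined. By the slice theorem \cite{OR}, the remaining points form the boundary of $Q$. It consists of edges, where the stabiliser is the circle generated by a primitive vector $v$, and isolated corners, where the vectors of the two adjacent edges form a basis of $\Z^2$. In slice coordinates, $g_Q$ extends smoothly by reflection in the edges. So the double $\widehat Q$ is a Riemann surface. At a corner its coordinate is the square of an isothermal coordinate.

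\begin{lemma}\label{product}
$Q^\circ$ is diffeomorphic to $\R\times\Sigma$, where $\Sigma$ is a line or a circle, in such a way that $\log A$ is the first coordinate.
\end{lemma}

\begin{proof}
By \eqref{identities}, the vector field $\nabla\log A/|\nabla\log A|^2_Q$ has length at most $1/2$. Its flow changes $\log A$ at unit rate and so cannot reach $\del Q$ in finite time. Hence the flow is complete.
\end{proof}

In particular, the sets $\{A>t\}$ and $\{A=t\}$ are connected for $t>0$. We call the trajectories of this flow, run in the direction in which $A\to0$, \emph{descending lines}.

\begin{lemma}\label{boundary}
Let $I$ be a component of $\del Q$, and choose the basis so that $X_1$ is the vector of an edge of $I$. Then $|\mu_1|\geq1$ on $I$. The function $\zeta$ extends holomorphically across $I$ and maps it bijectively to an open real interval, on which $f$ is a unimodular function of $\eta$.
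\end{lemma}

\begin{proof}
Along an edge with vector $v=(p,q)$, the flow of $v$ rotates the normal plane, and hence $\Lambda^+$, at unit speed. So $|\mu_v|=1$ there.

Let $I'$ be the component of $I\cap\{\mu_1\neq0\}$ containing the chosen edge. The functions $f=1/|\mu_1|$, $\eta=f^2\langle\mu_1,\mu_2\rangle$ and $\rho=f^2A$ are continuous up to $I'$, where $\rho=0$. So $\zeta$ extends by reflection, and by the Hopf lemma it is a local coordinate, strictly monotone along $I'$. By \eqref{moment}, $f=p+q\eta$ on each edge, for the right choice of the sign of $v$. At a corner, Lemma \ref{expansion} applies with $k\neq0$, and $\lambda>0$ forces $k>0$. So $f$ is a concave function of $\eta$ on $I'$. It equals $1$ on the chosen edge, so $f\le1$ on $I'$. Hence $I'$ is closed in $I$, and $I'=I$.
\end{proof}

\begin{lemma}\label{ends}
Let $U\subset Q$ be a closed set with compact frontier, on which $A$ is bounded. Then each $|\mu_X|$ tends to zero at infinity in $U$.
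\end{lemma}

\begin{proof}
Regard $U$ as a subset of $M$. Suppose that $\varphi\geq0$ is smooth, bounded on $U$, and satisfies $\Delta_M\varphi\geq4\varphi$. By Laplacian comparison, the distance $r$ from any point $p$ satisfies $\Delta_M\cosh r\le4\cosh r$ in the barrier sense. So $\varphi(p)\le\sup_U\varphi/\cosh R$ whenever $B(p,R)\subset U$, and $\varphi$ tends to zero at infinity in $U$. By \eqref{identities}, both $A^2$ and $|\mu_X|^2$ satisfy $\Delta_M\varphi\geq4\varphi$. Thus $A\to0$, and it remains to show that $|\mu_X|$ is bounded on $U$.

Let $A_0=\sup_UA$ and $\epsilon>0$. The function $|\mu_X|^{-1}+\epsilon\log(A_0/A)$ tends to $+\infty$ at infinity in $U$ and on $\{A=0\}$, and is strictly superharmonic elsewhere. So its minimum is attained on the frontier. Letting $\epsilon\to0$ shows that $|\mu_X|$ is bounded by its maximum on the frontier.
\end{proof}

\begin{lemma}\label{types}
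$Q$ is conformally equivalent to $S\cap\{y\geq0\}$, to $\D$, or to $\D\setminus\{0\}$. In the last case, $F\to\infty$ at the puncture and $F\to0$ at $\del\D$.
\end{lemma}

\begin{proof}
Suppose first that $\del Q$ is empty. Then $Q$ is not $\C$ or $\C\setminus\{0\}$, since otherwise the positive harmonic function $\rho$ would be constant, hence so would $f$, and $\lambda$ would vanish. If $\Sigma$ is a line, then $Q=\D$. If $\Sigma$ is a circle, then $Q$ is an annulus, and $f\to\infty$ on the end $\{A\le1\}$ by Lemma \ref{ends}. Since $\log f$ is superharmonic, it cannot tend to $+\infty$ along a boundary circle, so this end is a puncture.

Now suppose that $\del Q$ has a component $I$. By Lemma \ref{boundary}, $I$ is a properly embedded line on which some $|\mu_X|$ is at least $1$. So no set $U$ as in Lemma \ref{ends} contains a ray of $I$. Taking $U=\{A\le1\}$ shows that $\Sigma$ is not a circle, so $Q^\circ$ is a disc.

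If $\del Q$ had a second component, we could join it to $I$ by a compact arc through $Q^\circ$. This arc would divide $Q$ into two sides, each containing a ray of $I$. For large $t$ the connected set $\{A>t\}$ misses the arc, so $A$ would be bounded on one side. This is again impossible.

So $\del Q$ is a single line, and $\widehat Q$ is $S$ or $\C$, with $\del Q$ the real axis. Suppose that $\widehat Q=\C$, and choose the basis as in Lemma \ref{boundary}. Then $\zeta$ is entire, real on $\R$ and preserves the upper half-plane, so it is affine. The boundary value of $f$ is positive and concave on all of $\R$, so it equals $1$. Hence $f=1+\rho^2h$, with $h$ harmonic on $\R^5$ and $h\geq-\rho^{-2}$. Averaging over large spheres gives $h\geq0$ on the axis. But there $-2h=\lambda>0$.
\end{proof}

\subsection{From a complete metric to the holomorphic data}

We treat the three cases of Lemma \ref{types} in turn. In each, completeness determines $f$.

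\begin{lemma}\label{puncture}
If $Q=\D\setminus\{0\}$, then $\zeta$ extends to $\D$ with $\rho>0$, and $F=cG(\cdot,0)$.
\end{lemma}

\begin{proof}
The first statement is Riemann's removable singularity theorem. By B\^ocher's theorem, $F-cG(\cdot,0)$ is a smooth solution on $\D$ for some $c\geq0$. It tends to zero at $\del\D$, so it vanishes.
\end{proof}

\begin{lemma}\label{discnec}
If $Q=\D$, then $F=cK_\xi$ for some $\xi\in\del\D$.
\end{lemma}

\begin{proof}
Let $\psi$ be as in \eqref{disc}. By \eqref{identities}, $|\nabla\log A|_Q^2\le4+e^{-\psi}$. So \eqref{laplacian}, \eqref{disc} and Lemma \ref{OY} give $\lambda\geq\frac78\lambda_\D$. By \eqref{Feq}, $\log F$ then increases along descending lines at a rate of at least $\gamma=\sqrt{7/8}$ per unit of hyperbolic length.

Harnack's inequality gives $F\le C(1-|z|)^{-m}$ for some $m>0$. So the descending line from $p$ has Euclidean length at most
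\begin{equation}\label{length}
\int_0^\infty C\bigl(e^{\gamma s}F(p)\bigr)^{-1/m}\diff s\le CF(p)^{-1/m},
\end{equation}
and it converges to a point of $\del\D$.

We claim that all descending lines have the same limit. If two do not, join them along the level set $F=1$. This gives a crosscut $\Gamma$ of $\D$ on which $F\geq1$. The set $\{F<1\}$ is connected, so it lies on one side of $\Gamma$. The other side is bounded by $\Gamma$ and an arc $J$ of $\del\D$. From a point $z$ on that side, follow the descending line backwards. Since $F\to0$, the line must meet $\Gamma$, so $\log F(z)\geq\gamma\, d_{\rm hyp}(z,\Gamma)$. Hence $F\geq c(1-|z|)^{-\gamma}$ near any compact subarc of the interior of $J$. The positive harmonic function $\rho$ is at least $c(1-|z|)$, and $\gamma>1/2$. So $f=F\sqrt\rho$ tends to $+\infty$ uniformly at the subarc. This is impossible for the superharmonic function $\log f$, as one sees by comparing with multiples of harmonic measure.

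Let $\xi$ be the common limit. By \eqref{length}, $|p-\xi|\le CF(p)^{-1/m}$. So each $\xi'\in\del\D\setminus\{\xi\}$ has a neighbourhood on which $F$ is bounded. As $p\to\xi'$, the descending line from $p$ travels an unbounded hyperbolic distance before it leaves this neighbourhood. Hence $F(p)\to0$, and Lemma \ref{martin} applies.
\end{proof}

\begin{lemma}\label{stripnec}
If $Q=S\cap\{y\geq0\}$, with the basis chosen as in Lemma \ref{boundary}, then $f$ is the least non-negative solution of \eqref{eq} with its boundary values.
\end{lemma}

\begin{proof}
\emph{Step 1: $g_Q\geq c\,g_S$.} The section $\mu_1$ vanishes nowhere, so $f=1/|\mu_1|$ is a smooth positive solution of $\Delta_Mf=-2f$ on $M$. The Cheng--Yau estimate gives $|\bu|\le C\sqrt\lambda$. (It is applied to the same function in \cite{LL2}.)

Let $\psi$ and $\chi$ be as in Lemma \ref{strip}. As a function on $M$, $\psi$ is smooth away from the fixed points, and it tends to $+\infty$ at them by Lemma \ref{expansion}. We have $(1-\kappa)|\br|\le\sqrt\lambda$ everywhere, and $|\br|\le C\sqrt{\lambda_S}$ for $y>1/8$. So \eqref{laplacian} and \eqref{stripineq} give
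\[
\Delta_M\psi\le6-c_0e^{-\psi}+C(1+e^{-\psi/2})|\nabla\psi|_Q .
\]
This holds over the edges too, by continuity. Now apply Lemma \ref{OY}.

\emph{Step 2: a descending line on which $f$ is bounded converges to a point of $\del Q$.} Parametrise the line by $g_Q$-arclength and put $\nu=|\nabla\log A|_Q$. Since $\bu\cdot(2\bu-\br)=|\bu|^2+\lambda\geq\lambda$,
\begin{equation}\label{rate}
(\log f)^{\textstyle\cdot}\geq1/\nu .
\end{equation}
Let $\delta$ be the $g_S$-distance to the axis, and let $\varsigma$ be the $g_S$-speed of the line. Then $|\dot\delta|\le\varsigma\le C$. Write $\log A=\log\sin y+E$, where $E=\log(2\sigma\cos y)-2\log f$. By Step 1 and Lemma \ref{strip}, $|\nabla E|_Q\le C_0$ for some constant $C_0$.

Where $\nu\geq2C_0$, the angle between $\nabla\log A$ and $\nabla y$ is at most $\pi/6$, so $\varsigma+2\dot\delta\le0$. Where $\nu<2C_0$, inequality \eqref{rate} bounds $(\log f)^{\textstyle\cdot}$ below by a positive constant. In both cases
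\[
\varsigma+2\dot\delta\le C(\log f)^{\textstyle\cdot}.
\]
If $f$ is bounded, integration shows that the line has finite $g_S$-length. So it converges in $Q$, to a point where $A=0$.

\emph{Step 3: $f\le1$, and $f\to0$ uniformly as $y\to\pi/2$.} Let $B\subset Q^\circ$ be the set of points whose descending lines converge to a point of $\del Q$. Near any point of the axis, $\log f$ is Lipschitz in $z$ by Lemma \ref{expansion}, so $\nabla\log A=y^{-1}\nabla y+O(1)$. Hence every descending line which comes close enough to that point converges to the axis. This shows that $B$ is open and non-empty.

Since $f$ increases along descending lines and $f\le1$ on $\del Q$, we have $f\le1$ on $B$. By continuous dependence, $f\le1$ along the whole descending line from any point of the closure of $B$ in $Q^\circ$. So $B$ is closed by Step 2, and $B=Q^\circ$.

For $y\geq1/8$, the function $\nu$ is bounded, by \eqref{identities}, Lemma \ref{strip} and Step 1. There \eqref{rate} gives $(\log f)^{\textstyle\cdot}\geq c|\dot\delta|$. Following the descending line to the axis, we conclude that $f\le Ce^{-c\delta}$.

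\emph{Step 4: conclusion.} Let $\tilde f\geq0$ be another solution with the same boundary values. Then $f-\tilde f\le f\le1$, and $f-\tilde f$ vanishes on the axis. Fix $y_1<\pi/2$. By Lemma \ref{strip}, on $0<y\le y_1$ the $x$-component of $\br$ is bounded and its $y$-component is bounded below. So for large $K$, and then large $K'$, the positive function
\[
W=\sqrt{1+x^2}+K'(1-e^{-Ky})
\]
satisfies $LW<0$ there. The maximum principle, applied to $f-\tilde f-\epsilon W$ with $\epsilon\to0$, gives $f-\tilde f\le\sup_{y=y_1}f$ on $0\le y\le y_1$. Let $y_1\to\pi/2$ and use Step 3.
\end{proof}

\begin{proposition}\label{necessary}
For a suitable basis of the lattice, $(M,g)$ is equivariantly isometric, preserving orientation, to the manifold defined by data of type {\rm(I)}, {\rm(II)} or {\rm(III)}.
\end{proposition}

\begin{proof}
By Proposition \ref{local}, the part of $M$ over $Q^\circ$ is a flat $T^2$-bundle with metric \eqref{metric}. The bundle is trivial when $Q^\circ$ is a disc, and is otherwise determined by its holonomy. Lemmas \ref{boundary} and \ref{types}--\ref{stripnec} identify $Q$, $\zeta$ and $f$. Finally, $M$ is the metric completion of this open set.
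\end{proof}

\subsection{From the holomorphic data to a complete metric}

For the converse we must first show that $\lambda$, defined by the formula in \eqref{lambda}, is positive. This is done on compact subdomains. A \emph{comparison function} is a non-zero function of the form $H=|s_1+t_1\zeta|+|s_2+t_2\zeta|$, with $s_i,t_i$ real. It solves \eqref{eq}, and on the axis it is convex in $\eta$.

\begin{lemma}\label{nodal}
Let $\Omega$ be a Jordan domain on which $\rho>0$, with $\zeta$ holomorphic near $\overline\Omega$. Let $f$ be continuous on $\overline\Omega$ and a positive solution of \eqref{eq} in $\Omega$, except possibly at one interior point where it tends to $+\infty$. Suppose that, for every comparison function $H$, we have $f\not\equiv H$ and the subset $\{f>H\}$ of $\overline\Omega$ is connected. Then $\lambda>0$ at every point of $\Omega$ where $f$ is finite.
\end{lemma}

\begin{proof}
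We have $\lambda=|\bu-\br/2|^2-|\br/2|^2$. At a point $z_0$, the vectors $\nabla\log|s+t\zeta|$ trace out the circle with centre $\br/2$ and radius $|\br|/2$. If $\lambda(z_0)\le0$, then $\bu(z_0)$ is a convex combination of two of them. So some comparison function $H$ has the same value and gradient as $f$ at $z_0$.

The real-analytic solution $f-H$ then vanishes at $z_0$ to a finite order $d\geq2$, and its leading term is a harmonic polynomial. So there are $2d$ short rays from $z_0$ on which $f-H$ is alternately positive and negative. Join two of the positive rays inside $\{f>H\}$. This gives a Jordan curve through $z_0$, on which $f\geq H$, and which encloses the initial part of a negative ray. This contradicts the minimum principle.
\end{proof}

\begin{proposition}\label{sufficient}
Any data of type {\rm(I)}, {\rm(II)} or {\rm(III)} define a smooth, complete, anti-self-dual Einstein metric of scalar curvature $-12$.
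\end{proposition}

\begin{proof}
\emph{Types {\rm(II)} and {\rm(III)}.} Let $F$ be the Dirichlet Green function of \eqref{Feq} on $\Omega=\{|z|<R\}$, where $R<1$, with pole at $p$. Put $f=F\sqrt\rho$. By the maximum principle, every component of $\{f>H\}$ contains $p$. So $\lambda>0$ by Lemma \ref{nodal}.

Now $|\nabla\log F|\to\infty$ at $p$, and also at $\del\Omega$ by the Hopf lemma. So $\psi=\log(\lambda/\lambda_\D)$ attains its minimum in $\Omega\setminus\{p\}$, and \eqref{disc} gives $\lambda\geq\frac78\lambda_\D$. Letting $R\to1$, this bound holds for $F=G(\cdot,p)$. It is unchanged by scaling $F$, so letting $p\to\xi$ proves it for $F=K_\xi$.

This gives positivity in both types, and completeness at $\del\D$. Near the puncture in type (III), $\sqrt\lambda\geq\frac12|\nabla\log F|$ and $F\to\infty$, so the metric is complete there too.

\emph{Type {\rm(I)}: approximation.} Exhaust $S$ by an increasing sequence of relatively compact smooth Jordan domains, symmetric under conjugation. Choose them so that, near its two real points, each boundary curve is a level curve of $\eta$. Let $\Omega_n$ be their upper halves, and $[\eta_n^-,\eta_n^+]$ the images of their real segments. Put
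\[
f_{0,n}=\min\bigl(f_0,\ N_n(\eta-\eta_n^-),\ N_n(\eta_n^+-\eta)\bigr).
\]
Take $N_n$ increasing so quickly that, on each compact subinterval of $\zeta(\R)$, $f_{0,n}=f_0$ for large $n$.

Let $f_n$ solve \eqref{eq} on $\Omega_n$, with boundary values $f_{0,n}$ on the real segment and $0$ on the rest of the boundary. Perron's method applies, because $|\zeta-\eta_0|$ is a barrier at the point of the axis where $\zeta=\eta_0$. By concavity and the maximum principle,
\begin{equation}\label{upper}
0<f_n\le|p+q\zeta|\quad\text{in }\Omega_n
\end{equation}
for every affine piece $p+q\eta$ of $f_0$ or of $f_{0,n}$.

The $f_n$ increase, so they converge smoothly in the interior to a solution $f$. By \eqref{upper} and $f\geq f_n$, it is continuous on $Q$ with boundary values $f_0$. Any non-negative solution with these boundary values dominates each $f_n$, so $f$ is the least one.

\emph{Type {\rm(I)}: positivity.} Let $\lambda_n$ correspond to $f_n$, and let $H$ be a comparison function. Every component of $\{f_n>H\}$ meets $\del\Omega_n$, necessarily in the real segment. There $f_n-H$ is concave in $\eta$, so it is positive on an interval, if anywhere. Also $H>0=f_n$ on the boundary off the axis. Thus Lemma \ref{nodal} gives $\lambda_n>0$ in $\Omega_n$.

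We next examine $\lambda_n$ at each kind of boundary point, using $\zeta$ as the coordinate near the axis.
\begin{itemize}
\item On an edge where $f_{0,n}=p+q\eta$, Lemma \ref{expansion} and \eqref{upper} give $|p+q\zeta|-f_n=\rho^2\tilde h$, with $\tilde h\geq0$ harmonic on a ball in $\R^5$. It is not identically zero, so it is positive. On the edge, $\lambda_n=2\tilde h/f_n>0$.
\item At a corner of $f_{0,n}$, $\lambda_n\to\infty$ by Lemma \ref{expansion}.
\item At a boundary point off the axis, $f_n=0$ and $\nabla f_n\neq0$ by the Hopf lemma, so $\lambda_n\to\infty$.
\item At an endpoint $\eta_n^\pm$, extend $f_n$ by odd reflection in the line $\eta=\eta_n^\pm$. The extension has affine boundary values with non-zero slope. By Lemma \ref{expansion}, $\lambda_nf_n^2\to N_n^2$, and again $\lambda_n\to\infty$.
\end{itemize}

\emph{Type {\rm(I)}: completeness.} It follows that $\psi=\log(\lambda_n/\lambda_S)$ attains its minimum either in $\Omega_n$ or on an edge. In the first case, \eqref{stripineq} gives $6\lambda_n\geq c_0\lambda_S$ at that point. In the second case, $\psi$ is smooth and even in $y$ near the point, so $\Delta\psi\geq0$ there, and $\br\cdot\nabla\psi\to\psi_{yy}\geq0$ as we approach it vertically. So the same conclusion holds. Hence $\lambda_n\geq(c_0/6)\lambda_S$ on all of $\Omega_n$.

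Letting $n\to\infty$ gives $\lambda\geq(c_0/6)\lambda_S$ in the interior of $Q$, and on the edges by continuity. By Lemma \ref{smooth}, $g$ is smooth. It is anti-self-dual and Einstein by Proposition \ref{local}. It is complete because $g_Q\geq(c_0/6)g_S$ and the projection to $Q$ is proper.
\end{proof}

Propositions \ref{necessary} and \ref{sufficient} together prove the main result.

\begin{theorem}\label{main}
Let $(M,g)$ be a connected oriented Riemannian four-manifold with an effective isometric action of $T^2$. Then $g$ is complete, anti-self-dual and Einstein with scalar curvature $-12$ if and only if, for some basis of the lattice, $(M,g)$ is equivariantly isometric, preserving orientation, to the manifold defined by data of type {\rm(I)}, {\rm(II)} or {\rm(III)}. All data of these types occur.
\end{theorem}

The only redundancy in the list is the choice of basis and of coordinate on $Q$.

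\begin{theorem}\label{classification}
Two sets of data define manifolds related by an orientation-preserving isometry which matches $X_1,X_2$ if and only if they have the same type and:
\begin{itemize}
\item in type {\rm(I)}, they have the same $f_0$, and the functions $\zeta$ differ by a real translation of $z$;
\item in type {\rm(II)}, the pairs $(\zeta,F)$ differ by an automorphism of $\D$;
\item in type {\rm(III)}, they have the same $c$ and the same holonomy, and the functions $\zeta$ differ by a rotation of $\D$.
\end{itemize}
\end{theorem}

\begin{proof}
The Riemann surface $Q$, the flat connection and, by \eqref{moment}, the functions $\zeta$ and $f$ are invariants of $(M,g,X_1,X_2)$. They in turn determine the metric. The maps listed are the biholomorphisms of $Q$.
\end{proof}

\section{Consequences and examples}\label{consequences}

\subsection{Topology and non-compact symmetry groups}

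The restriction on self-intersections in the next result is due to Calderbank--Singer \cite{CS1}, as is existence for finite chains; for infinite chains see \cite{CS3}. The new point is that the list is exhaustive.

\begin{corollary}
The four-manifolds which carry a complete anti-self-dual Einstein metric of negative scalar curvature with an effective isometric $T^2$-action are $\R^4$, $S^1\times\R^3$, $T^2\times\R^2$, $T^3\times\R$, and the linear plumbings of finitely or infinitely many spheres, each of self-intersection at most $-3$.
\end{corollary}

\begin{proof}
Types (II) and (III) give $T^2\times\R^2$ and $T^3\times\R$. In type (I), one edge gives $S^1\times\R^3$ and two edges give $\R^4$. Otherwise $M$ is a linear plumbing, with one sphere for each edge lying between two corners \cite{OR}. For such an edge, $v_{j-1}+v_{j+1}=e_jv_j$ for an integer $e_j$. The corner charts in Lemma \ref{smooth} have the complex orientation, so the sphere has self-intersection $-e_j$. Put $\ell_j=p_j+q_j\eta$. On the $j$th edge we have $\ell_{j\pm1}>\ell_j>0$, so $e_j>2$.

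Conversely, given integers $e_j\geq3$, define $\ell_j$ by the same recurrence, starting from $\ell_0=1$ and $\ell_1=1-\eta$. Then
\[
\ell_{j+1}-\ell_j=(\ell_j-\ell_{j-1})+(e_j-2)\ell_j.
\]
By induction, for $j\geq1$ the slopes decrease, and $\ell_{j+1}$ crosses $\ell_j$ after $\ell_j$ has crossed $\ell_{j-1}$ and before $\ell_j$ vanishes. The same holds in the other direction. So the $\ell_j$ are the pieces of a unimodular function on a bounded interval. Take $\zeta$ to be an affine function of $\tanh z$ which maps $\R$ onto this interval.
\end{proof}

The local results of \cite{CP,Fine} need only two commuting Killing fields. Up to coverings, the same is true here.

\begin{corollary}
A complete anti-self-dual Einstein four-manifold of scalar curvature $-12$ with two linearly independent commuting Killing fields is a Riemannian covering of one of the manifolds in Theorem \ref{main}.
\end{corollary}

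\begin{proof}
The closure of the group generated by the two fields is a connected abelian Lie group of dimension at least two. It contains a closed subgroup $T^k\times\R^{2-k}$, which acts properly. The subgroup $\Z^{2-k}$ is discrete and torsion-free, so it acts freely, and the quotient manifold has an effective isometric $T^2$-action.
\end{proof}

\subsection{Relation to the Calderbank--Pedersen and Calderbank--Singer metrics}

Where $\zeta'\neq0$ we may take $z=\zeta$. Then \eqref{Feq} says that $F$ is an eigenfunction of the hyperbolic Laplacian with eigenvalue $3/4$, and \eqref{metric} is the metric of \cite[Theorem 1.1]{CP}. By \cite[\S4]{Fine}, this description is equivalent to the one by odd holomorphic functions. Theorem \ref{main} therefore determines which of those germs occur in complete toric manifolds. The simplest data of type (II) give locally symmetric spaces: a constant $\zeta$ gives a quotient of real hyperbolic space, and a biholomorphic $\zeta$, with $F=\rho^{3/2}$, gives a quotient of the complex hyperbolic plane.

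In the constructions of \cite{CS1}, the space of orbits is a domain in the closed hyperbolic plane, so $\zeta$ is injective. The conformally ALE metrics of \cite{ALR} are those of a finite-dimensional family on each manifold, in which $f$ is a finite linear combination of the functions $|s+t\zeta|$.

The full moduli space is larger, even on $\R^4$ with the standard action. There we may take $f_0=\min(1,1-\eta)$ and put the corner at $z=0$. By Theorems \ref{main} and \ref{classification}, the complete metrics are then in one-to-one correspondence with the holomorphic functions $\zeta$ on $S$ such that
\[
\im\zeta>0\ \text{ for }y>0,\qquad \zeta(\R)\subset(-\infty,1),\qquad \zeta(0)=0.
\]
These form an infinite-dimensional convex set. For $t>0$ it contains
\[
\zeta(z)=\tfrac12\bigl(\tanh(z-t)+\tanh(z+t)\bigr),
\]
which has a critical point at $z=iy$ when $\tanh t\,\tan y=1$. The corresponding metric on $\R^4$ is smooth and complete. Its space of orbits is a branched double cover of the hyperbolic plane, so for this torus action it does not arise from an eigenfunction on any domain in that plane.

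\end{document}
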